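\documentclass[a4paper,oneside,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}

\title[Exotic Dehn twists beyond the Bauer--Furuta invariant]{Exotic Dehn twists beyond the Bauer--Furuta invariant: instantons, non-spin 4-manifolds, and projective planes}
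\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a sufficient condition, in terms of Donaldson invariants, for the bundle $H^+$ of a smooth family of 4-manifolds to be spin. It involves no divisibility of a characteristic class. We deduce that Dehn twists along $\Sigma(2,3,7)$ are exotic on infinitely many non-spin irreducible symplectic 4-manifolds, and remain exotic after any number of blow-ups. We also show that the twist in a Lagrangian $\RP^2$ is an exotic diffeomorphism of a closed simply-connected 4-manifold, and that the families Bauer--Furuta invariants do not detect it. Thus instantons carry information about diffeomorphisms that these invariants miss. The proofs compare the index bundles of seven instanton moduli spaces, indexed by the points of a Fano plane.
\end{abstract}

\maketitle

\section{Main results}

\subsection{Summary}
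Call a diffeomorphism \emph{exotic} if it is isotopic to the identity through homeomorphisms but not through diffeomorphisms. Ruberman \cite{Ru98} found the first examples in dimension four by means of instantons, on connected sums. He later detected such examples with the Seiberg--Witten equations \cite{Ru01}, which have been the main tool since then.

Exotic diffeomorphisms of irreducible simply-connected closed 4-manifolds were found by Baraglia--Konno \cite{BK24}. Explicit ones, given by Dehn twists, appear in \cite{KLMM,Ko26,Mu,YZ}. All these works need a spin$^c$ structure with odd Seiberg--Witten invariant whose first Chern class is highly divisible. The weakest such hypothesis is divisibility by $8$, due to Konno \cite{Ko26}, who uses it to frame the families Dirac index. In particular, all these manifolds are spin.

We show that Yang--Mills theory goes past this restriction.
\begin{itemize}
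\item[(i)] We prove a constraint on smooth families whose only gauge-theoretic hypothesis is that certain Donaldson invariants are odd (Theorem~\ref{thm:constraint}).
\item[(ii)] We obtain exotic Dehn twists on non-spin irreducible 4-manifolds and on all their blow-ups (Theorem~\ref{thm:seifert}).
\item[(iii)] We give an exotic diffeomorphism supported near a projective plane, and prove that the families Bauer--Furuta invariants do not detect it (Theorems~\ref{thm:projective} and~\ref{thm:BF}).
\end{itemize}
Witten's conjecture \cite{Wi} says that Donaldson invariants contain nothing beyond Seiberg--Witten invariants. By (iii), the corresponding expectation for diffeomorphisms fails, even for the stable homotopy refinement of the latter. We know of no example as in (ii) or (iii) in the literature.

\subsection{A constraint on families from instantons}
Let $X$ be a closed oriented simply-connected smooth 4-manifold with $b^+(X)\equiv7\bmod8$. Let $w\in H^2(X;\Z/2)$ be a nonzero class whose integral lifts have square divisible by $4$. There is a unique $\SO(3)$-bundle on $X$ with
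\[
w_2=w,\qquad p_1=-\tfrac32\,(1+b^+(X)).
\]
Its moduli space of anti-self-dual connections has dimension zero. The signed count of its points is the degree zero Donaldson invariant $D(X,w)\in\Z$, defined up to sign.

\begin{defi}
A \emph{Fano subspace} for $X$ is a 3-dimensional subspace $V\subset H^2(X;\Z/2)$ such that $D(X,w)$ is defined and odd for all seven nonzero $w\in V$.
\end{defi}

All families below have structure group $\Diff^+(X)$. For a family $E\to B$, let $H^+(E)\to B$ be the bundle of self-dual harmonic 2-forms on the fibers. We call a real virtual bundle \emph{spin} if its classes $w_1$ and $w_2$ vanish.

\begin{thm}\label{thm:constraint}
Let $V$ be a Fano subspace for $X$. Let $E\to B$ be a smooth fiber bundle with fiber $X$ over a manifold, whose monodromy fixes every element of $V$. Then $H^+(E)$ is spin.
\end{thm}

\subsection{Dehn twists on non-spin 4-manifolds}
A circle action on a 3-manifold $\Sigma\subset X$ defines a \emph{Dehn twist}: on a collar $\Sigma\times[0,1]$ one rotates the slices through a full turn. Write $\Tor(X)$ for the Torelli group, the kernel of $\pi_0(\Diff^+(X))\to\mathrm{Aut}(H^2(X;\Z))$.

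For $n$ a positive multiple of $4$, let $Y(n)$ be the rational blowdown of the elliptic surface $E(n)$ described in Section~\ref{sec:examples}. These manifolds go back to Gompf \cite{Go} for $n=4$ and to Fintushel--Stern \cite{FS97} in general. Each is symplectic, irreducible, and homeomorphic to $(2n-1)\CP^2\#(9n+2)\CPb$. Each contains the Milnor fiber $M(2,3,7)$.

\begin{thm}\label{thm:seifert}
Let $n$ be a positive multiple of $4$, let $k\geq0$, and put $X=Y(n)\#k\CPb$. The Dehn twist along $\Sigma(2,3,7)=\partial M(2,3,7)$ is an exotic diffeomorphism of $X$, and it is nonzero in $H_1(\Tor(X);\Z/2)$. Moreover, the homomorphism from $\pi_0(\Diff^+(X))$ onto its image in $\mathrm{Aut}(H^2(X;\Z))$ does not split.
\end{thm}

\subsection{Projective twists and the Bauer--Furuta invariant}
The manifold $Y=Y(4)$ is obtained from $E(4)$ by replacing a neighborhood of a section with the disk cotangent bundle of $\RP^2$. The geodesic flow is a circle action on the boundary of this disk bundle. The associated Dehn twist $\tau$ is Seidel's \emph{projective twist} \cite{Se}; see also \cite{AB}. It lifts to the Dehn twist on $T^*S^2$.

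\begin{thm}\label{thm:projective}
The projective twist $\tau$ is an exotic diffeomorphism of $Y\#k\CPb$ for every $k\geq0$.
\end{thm}

The Seiberg--Witten basic classes of $Y$ are $\pm K$, where $K^2=1$. The families Bauer--Furuta invariant of a diffeomorphism is the $S^1$-equivariant stable class of the monopole map of its mapping torus. One compares it with that of the identity by framing $H^+$ and the Dirac index. For a homologically trivial diffeomorphism, $H^+$ has a standard framing, which we always use.

\begin{thm}\label{thm:BF}
Let $\fs$ be a spin$^c$ structure on $Y$.
\begin{enumerate}
\item If $c_1(\fs)\neq\pm K$, the monopole map of the mapping torus of $\tau$ is equivariantly null-homotopic. After reversing the orientation of $Y$, this holds for every spin$^c$ structure.
\item If $c_1(\fs)=\pm K$, there is a complex framing of the Dirac index for which $\tau$ and the identity have the same equivariant families Bauer--Furuta invariant.
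\item There is a smooth bundle over $S^2$, with fiber homeomorphic to $Y$, whose Dirac index for $\pm K$ has $w_2\neq0$.
\end{enumerate}
\end{thm}

By (1) and (2), the invariants could detect $\tau$ only if one had a preferred real framing of the Dirac index for $\pm K$. The framings in \cite{KM20,Ko26} are natural under isomorphisms of families, and their existence depends only on the homeomorphism type of the fiber and on $c_1(\fs)$. Part (3) shows that no such framing exists here.

\subsection{Methods}
Over a surface, a zero-dimensional instanton moduli space becomes a closed surface. Wu's formula then shows that its index bundle is spin. One such condition says little, since the index depends on characteristic numbers of the family that we cannot control. We show that these unknown terms cancel in the sum over a Fano subspace, and that only $H^+$ remains.

Several ingredients have earlier counterparts. The identity $c_1(\text{Dirac index})=w_2(H^+)$ of Baraglia--Konno \cite{BK22} is the Seiberg--Witten analogue of our first step; see also Adachi \cite{Ad}. Our cancellation is a real version of the theorem of the cube, suggested by the use of $([L]-1)^4=0$ in \cite{Ko26}. Detecting a twist through its square root is an idea of Miyazawa \cite{Mi}, carried over to closed manifolds in \cite{Ko26}. Other mod $2$ uses of instantons include \cite{FS92}, and instantons in families are studied in \cite{Ru98,Ko21}.

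\section{A sum of seven index bundles}\label{sec:index}

In this section, $X$ is a closed oriented simply-connected smooth 4-manifold with $b^+(X)$ odd. We fix a smooth $X$-bundle $E\to B$ over a closed connected surface, which need not be orientable. Let
\[
\cD=d^*+d^+:\Omega^1\to\Omega^0\oplus\Omega^+
\]
act along the fibers. Coupling $\cD$ to real vector bundles on $E$ and taking the families index \cite{AS} gives a homomorphism $\ind:KO(E)\to KO(B)$. It is independent of the metrics and connections used, and
\begin{equation}\label{eq:trivial}
\ind(1)=-1-H^+(E).
\end{equation}

\begin{lem}\label{lem:even}
Let $\xi\in KO(E)$ have rank zero, and suppose that $w_1(\xi)$, $w_2(\xi)$ and $w_4(\xi)$ vanish. Then $\ind(\xi)$ is spin.
\end{lem}

\begin{proof}
The class $\lambda=p_1/2$ gives a map $B\mathrm{Spin}\to K(\Z,4)$ that is an isomorphism on $\pi_i$ for $i\leq7$. It is additive under direct sum and reduces to $w_4$ modulo $2$. So on a complex of dimension at most $6$, it identifies the group of stable bundles with spin structure with $H^4(-;\Z)$. Since $w_4(\xi)=0$, we can write $\xi=2\xi'$, where $\xi'$ is spin and has rank zero. The double of an orientable virtual bundle is spin, so it suffices to show that $\ind(\xi')$ is orientable.

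Restrict $E$ to a circle in $B$. The result is a mapping torus $T$, a closed oriented 5-manifold with $H^4(T;\Z)\cong H_1(T;\Z)\cong\Z$. The generator is dual to a section, which has a fiberwise tubular neighborhood $S^1\times\R^4$. Hence $\xi'|_T$ is the extension by zero of a class on $S^1\times\R^4$ pulled back from a compactly supported class on $\R^4$. By excision, its index is that of a product family over $S^1$. This index is trivial, so $w_1(\ind(\xi'))=0$.
\end{proof}

Let $y$ be the generator of $H^2(B;\Z/2)$, and use the same letter for its pullback to $E$. Since $H^1(X;\Z/2)=0$, the kernel of $H^2(E;\Z/2)\to H^2(X;\Z/2)$ is spanned by $y$. Note that $y$ annihilates every class that vanishes on a fiber. We write $\mathbf w$ for the total Stiefel--Whitney class.

\begin{lem}\label{lem:correction}
Suppose that $u\in H^2(E;\Z/2)$ restricts to $w\in H^2(X;\Z/2)$, where $w^2=0$. Then there is $\zeta\in KO(E)$ of rank zero such that $\mathbf w(\zeta)=1+y+yu$ and $\ind(\zeta)$ is spin.
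\end{lem}

\begin{proof}
Choose a complex line bundle $L\to X$ with $w_2(L)=w$. Choose a complex line bundle $\ell\to B$ that is trivialized outside a disk $\Delta$ and has $w_2(\ell)=y$. On $E|_\Delta=X\times\Delta$, the difference $L\otimes\ell-L$ is trivialized along the boundary, so it extends by zero to $E$. Let $\zeta$ be the underlying real class. Then
\[
\mathbf w(\zeta)=1+y(1+u)^{-1}=1+y+yu .
\]
The index of $\zeta$ is the real class underlying $j(\ell-1)$, where
\[
j=\ind_\C(\cD\otimes L)=-c_1(L)^2-(1+b^+(X)).
\]
Both terms are even, so $\ind(\zeta)$ is spin.
\end{proof}

The main result of this section is the following cancellation.

\begin{prop}\label{prop:seven}
Let $V\subset H^2(X;\Z/2)$ be a 3-dimensional subspace with $w^2=0$ for all $w\in V$. For each nonzero $w\in V$, let $\fg_w\to E$ be an oriented real vector bundle of rank $3$ such that $w_2(\fg_w)$ restricts to $w$ on a fixed fiber. Then
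\[
H^+(E)+\sum_{w\in V\setminus0}\ind(\fg_w)
\]
is spin.
\end{prop}

\begin{proof}
Every element of $V$ extends to $E$, so we may choose a linear lift $w\mapsto u_w\in H^2(E;\Z/2)$. Then $w_2(\fg_w)=u_w+\epsilon_wy$ with $\epsilon_w\in\{0,1\}$. Since $Sq^1y=0$,
\[
\mathbf w(\fg_w)=1+u_w+\epsilon_wy+Sq^1u_w .
\]
Let $\zeta_w$ be the class given by Lemma~\ref{lem:correction} for $u_w$. The classes $y^2$, $yu_w^2$ and $y\,Sq^1u_w$ vanish. Multiplying out, we find
\[
\mathbf w(\fg_w-\epsilon_w\zeta_w)=1+u_w+Sq^1u_w .
\]
Now put
\[
\xi=\sum_{w\in V\setminus0}(\fg_w-3-\epsilon_w\zeta_w).
\]
Then $w_1(\xi)=0$, and $w_2(\xi)$ and $w_4(\xi)$ are the first two elementary symmetric functions of the seven classes $u_w$. Let $a,b,c$ be the lifts of a basis of $V$. Each of them occurs in four of the $u_w$, and each pair of them occurs together in two. Therefore
\begin{align*}
w_2(\xi)&=4(a+b+c)=0,\\
w_4(\xi)&=\tbinom42(a^2+b^2+c^2)+(4\cdot4-2)(ab+bc+ca)=0 .
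\end{align*}
By Lemma~\ref{lem:even}, $\ind(\xi)$ is spin. Using \eqref{eq:trivial}, we have
\[
H^+(E)+\sum_w\ind(\fg_w)=\ind(\xi)+\sum_w\epsilon_w\,\ind(\zeta_w)-21-20H^+(E).
\]
Four times any real bundle is spin, so each term on the right is spin.
\end{proof}

\section{Families of instanton moduli spaces}

Throughout this section, $X$ is closed, oriented and simply-connected, with $b^+(X)\equiv7\bmod 8$.

\subsection{Moduli spaces over a surface}
Let $E\to B$ be a smooth $X$-bundle over a closed connected surface. Let $w\neq0$ be a class fixed by the monodromy for which $D(X,w)$ is defined. Given a fiberwise metric, let $\cM_w$ be the space of pairs $(b,[P,A])$ such that
\begin{itemize}
\item $b\in B$, and $P\to E_b$ is an $\SO(3)$-bundle with $w_2(P)=w$ and $p_1(P)=-\frac32(1+b^+(X))$;
\item $A$ is an anti-self-dual connection on $P$, and $[P,A]$ is the isomorphism class of the pair.
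\end{itemize}
Over a disk in $B$, this is the usual parameterized moduli space. Let $p_w:\cM_w\to B$ be the projection.

We recall the standard facts from \cite[Sections 4.2--4.4]{DK}. There is no flat connection with $w_2=w$, because $X$ is simply-connected and $w\neq0$. Non-flat reducible solutions occur in codimension $b^+(X)>2$ in the space of metrics, so a generic fiberwise metric has none, at any energy. For a generic fiberwise metric, all the parameterized moduli spaces are also regular. Those of lower energy have dimension at most $2-8$ and are empty. By Uhlenbeck's compactness theorem, $\cM_w$ is a closed surface. The mod $2$ degree of $p_w$ is $D(X,w)$.

The connections in $\cM_w$ have holonomy $\SO(3)$, so they have no nontrivial automorphisms. Hence there is a universal oriented rank $3$ bundle $\fg_w\to p_w^*E$. The operator $\cD$ coupled to $\fg_w$ is the linearization of the gauge-fixed equations along the fibers. Writing $I_w=\ind(\fg_w)$, we therefore have
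\begin{equation}\label{eq:tangent}
T\cM_w=p_w^*TB+I_w\quad\text{in }KO(\cM_w).
\end{equation}

\begin{lem}\label{lem:wu}
If $D(X,w)\neq0$, then $I_w$ is spin.
\end{lem}

\begin{proof}
For each fiber, the space of gauge equivalence classes of irreducible connections is connected, and the determinant line of the index is orientable on it \cite{Do}. Its two orientations form a double cover $\tilde B\to B$, and $w_1(I_w)$ is the pullback of the class of this cover. The signed count of instantons is invariant under deformation of the metric. It is therefore a locally constant function on $\tilde B$, and the deck transformation changes its sign. Since it is nonzero, the cover is trivial. Thus $w_1(I_w)=0$.

Now \eqref{eq:tangent} gives $w_1(\cM_w)=p_w^*w_1(B)$ and $w_2(\cM_w)=p_w^*w_2(B)+w_2(I_w)$. Wu's formula $w_2=w_1^2$ holds on both $\cM_w$ and $B$. Hence $w_2(I_w)=0$.
\end{proof}

\subsection{The constraint}
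\begin{proof}[Proof of Theorem~\ref{thm:constraint}]
Classes in $H^1(B;\Z/2)$ and $H^2(B;\Z/2)$ are detected by maps from closed surfaces. So we may assume that $B$ is a closed connected surface.

For each nonzero $w\in V$, we have a map $p_w:\cM_w\to B$ of odd degree. Homotope these maps so that their product $\prod_w\cM_w\to B^7$ is transverse to the small diagonal. The preimage of the diagonal is a closed surface. Counting points over a common regular value shows that its projection to $B$ has odd degree. Choose a component $N$ on which the degree is odd. We obtain maps
\[
q:N\to B,\qquad r_w:N\to\cM_w,\qquad q\simeq p_w\circ r_w .
\]
The homotopies identify $q^*E$ with $r_w^*p_w^*E$. Pulling back the universal bundles gives seven bundles on $q^*E$ as in Proposition~\ref{prop:seven}. Their indices are $r_w^*I_w$, which are spin by Lemma~\ref{lem:wu}. The proposition now shows that $q^*H^+(E)$ is spin. A map of odd degree is injective on mod $2$ cohomology, so $H^+(E)$ is spin.
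\end{proof}

\subsection{From square roots to Dehn twists}
If $f^*$ is an involution of $H^2(X;\R)$, let $m(f)$ be the dimension of a maximal positive-definite subspace of its $(-1)$-eigenspace.

\begin{thm}\label{thm:root}
Let $V$ be a Fano subspace for $X$. Suppose that $f\in\Diff^+(X)$ fixes every element of $V$, that $(f^*)^2=\mathrm{id}$, and that $m(f)\equiv2\bmod4$. Then $f^2$ is nonzero in $H_1(\Tor(X);\Z/2)$.
\end{thm}

\begin{proof}
Otherwise $f^2$ is a product of squares in $\Tor(X)$, since every commutator is a product of squares. So there is a relation
\[
f^2g_1^2\cdots g_s^2=1\quad\text{in }\pi_0(\Diff^+(X)),\qquad g_i\in\Tor(X).
\]
It defines a smooth $X$-bundle $E$ over $B=\#^{s+1}\RP^2$, with monodromies $f,g_1,\dots,g_s$ along the cores of the crosscaps. These monodromies fix $V$.

Let $\ell\to B$ be the real line bundle that is nontrivial along the first core only. Then $w_1(\ell)^2\neq0$. The space of maximal positive-definite subspaces of $H^2(X;\R)$ is contractible, so we may compute $H^+(E)$ using one that is invariant under $f^*$. Thus $H^+(E)$ is the sum of $m(f)$ copies of $\ell$ and a trivial bundle, and
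\[
w_2(H^+(E))=\tbinom{m(f)}2\,w_1(\ell)^2\neq0 .
\]
This contradicts Theorem~\ref{thm:constraint}.
\end{proof}

Let $M(2,3,r)$ be the Milnor fiber of $y^2=x^3+t^r$, where $r$ is prime to $6$. Its boundary $\Sigma(2,3,r)$ is a homology sphere.

\begin{prop}\label{prop:milnor}
Suppose that $X$ has a Fano subspace and contains $M=M(2,3,r)$, where $b^+(M)\equiv2\bmod4$. Then the Dehn twist $\delta$ along $\partial M$ is exotic and is nonzero in $H_1(\Tor(X);\Z/2)$. Moreover, the homomorphism from $\pi_0(\Diff^+(X))$ onto its image in $\mathrm{Aut}(H^2(X;\Z))$ does not split.
\end{prop}

\begin{proof}
We use the square root of $\delta$ from \cite{KMT,Mi}. The involution $y\mapsto-y$ of $M$ has a ball as its quotient, so it acts as $-1$ on $H^2(M)$. On $\partial M$ it is the element $-1$ of the Seifert circle. Undoing this half turn in a collar, and extending by the identity, gives $f\in\Diff^+(X)$ with $f^2=\delta$.

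We have $H^2(X;\Z)=H^2(M;\Z)\oplus H^2(X\setminus M;\Z)$, and $f^*=(-1)\oplus1$. So $f$ acts trivially on $H^2(X;\Z/2)$, and $m(f)=b^+(M)$. By Theorem~\ref{thm:root}, $\delta$ is nonzero in $H_1(\Tor(X);\Z/2)$. It is topologically isotopic to the identity because it acts trivially on homology \cite{Qu,GGHKP}.

Theorem~\ref{thm:root} also applies to every other diffeomorphism inducing $f^*$. Hence the involution $f^*$ has no lift of order two to $\pi_0(\Diff^+(X))$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The manifolds $Y(n)$}
Let $n$ be a positive multiple of $4$. Consider the Weierstrass surface over $\CP^1$ given by
\[
y^2=x^3+t^{2n}x^2+(t^7+\varepsilon)(t-1)^{n-2}h(t),
\]
where $h$ is a general polynomial of degree $5n-5$ and $\varepsilon\neq0$ is small. Its only singularity is a point of type $A_{n-3}$ over $t=1$. The minimal resolution is $E(n)$. It has a section $S$ of square $-n$ and a fiber of type $I_{n-2}$ over $t=1$. Number the components of this fiber cyclically as $\Theta_0,\dots,\Theta_{n-3}$, with $\Theta_0$ meeting $S$.

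For $\varepsilon=0$, the surface acquires a singularity at the origin isomorphic to $y^2=x^3+t^7$. So $E(n)$ contains a copy of $M(2,3,7)$ disjoint from $S$ and from the $\Theta_i$.

Put $p=n-2$. The spheres $S,\Theta_0,\dots,\Theta_{n-5}$ form the linear plumbing $C_p$ with weights $(-p-2,-2,\dots,-2)$. For $n=4$ it consists of $S$ alone. Let $Y(n)$ be the result of replacing $C_p$ with the rational homology ball $B_p$ of \cite{FS97}. It still contains $M(2,3,7)$.

The sphere $\Theta_{n-4}$ meets the configuration once, in its last sphere. A meridian of that sphere generates $\pi_1(\partial C_p)$, which surjects onto $\pi_1(B_p)$. Hence $Y(n)$ is simply-connected. It has $b^+=2n-1$ and $b^-=9n+2$. It is not spin, since its signature $-7n-3$ is odd, and it is symplectic by \cite{Sy}.

We use three known results on the Donaldson series $\mathbb D_{X,c}$, where $c\in H^2(X;\Z)$ and $Q$ is the intersection form.
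\begin{itemize}
\item[(a)] If $X$ has simple type, then $\mathbb D_{X,0}=e^{Q/2}\sum_sa_se^{\kappa_s}$ and
\[
\mathbb D_{X,c}=e^{Q/2}\sum_s(-1)^{(c^2+\kappa_s\cdot c)/2}a_se^{\kappa_s}.
\]
This is the structure theorem of \cite{KM95}.
\item[(b)] The surface $E(n)$ has simple type, and $\mathbb D_{E(n),0}=e^{Q/2}\sinh^{n-2}(F)$, where $F$ is the fiber class \cite{FS97}.
\item[(c)] Suppose that $X$ has simple type and contains $C_p$. Suppose that every $\kappa_s$ vanishes on the $(-2)$-spheres of $C_p$, and that $|\kappa_s\cdot S|\leq p$ for its first sphere $S$. Then the rational blowdown has simple type. Its basic classes come from the $\kappa_s$ with $|\kappa_s\cdot S|=p$. They have coefficients $2^{p-1}a_s$ and squares $\kappa_s^2+p-1$ \cite[Section 7]{FS97}.
\end{itemize}
Only the terms $2^{2-n}e^{\pm(n-2)F}$ of (b) survive in (c). We obtain
\begin{equation}\label{eq:series}
\mathbb D_{Y(n),0}=e^{Q/2}\cosh(K),\qquad K^2=n-3 .
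\end{equation}
Likewise, the Seiberg--Witten basic classes of $Y(n)$ are $\pm K$, with invariants $\pm1$ \cite[Section 8]{FS97}. The blow-up formula shows that $Y(n)$ is minimal, and so it is irreducible by \cite{Kot}.

\begin{lem}\label{lem:fano}
For every $k\geq0$, the manifold $Y(n)\#k\CPb$ has a Fano subspace.
\end{lem}

\begin{proof}
Let $c\in H^2(Y(n);\Z)$ have square zero and nonzero reduction $w$. The constant term of $\mathbb D_{Y(n),c}$ is $\pm D(Y(n),w)$. Indeed, the other contribution to it comes from a 4-dimensional moduli space, while the dimensions for this $w$ are all divisible by $8$. Since $K$ is characteristic, $K\cdot c$ is even. So (a) and \eqref{eq:series} give
\[
\pm D(Y(n),w)=\tfrac12\bigl((-1)^{K\cdot c/2}+(-1)^{-K\cdot c/2}\bigr)=\pm1 .
\]
The intersection form has a primitive isotropic sublattice of rank $3$. Its reduction modulo $2$ is a Fano subspace. Finally, $D(X\#\CPb,w)=\pm D(X,w)$ for classes $w$ pulled back from $X$ \cite[Section 9.3]{DK}.
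\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seifert}]
We have $b^+(M(2,3,7))=2$. Apply Lemma~\ref{lem:fano} and Proposition~\ref{prop:milnor}.
\end{proof}

\subsection{The projective twist}\label{subsec:projective}
The pair $(E(4),S)$ is independent of the Weierstrass equation up to diffeomorphism. We now use the equation $y^2=x^3+t^{23}+\varepsilon$.

For $\varepsilon=0$, the surface is singular only at the origin. It carries a circle action with weights $(46,69,6)$ in $(x,y,t)$, and this action preserves $S$. Let $N$ be the complement of an invariant conical neighborhood of the origin. Then
\[
E(4)=M\cup N,\qquad M=M(2,3,23),
\]
and the action on $N$ restricts to the Seifert action on $\partial M$. Let $\nu\subset N$ be an invariant tubular neighborhood of $S$. Then
\[
Y=M\cup(N\setminus\nu)\cup B_2,
\]
where $B_2$ is the disk cotangent bundle of $\RP^2$.

\begin{proof}[Proof of Theorem~\ref{thm:projective}]
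Perform the blow-ups in the interior of $M$, and put $X=Y\#k\CPb$. Let $\delta$ be the Dehn twist along $\partial N$. We first show that $\delta$ is isotopic to a power of $\tau$.

The circle action on $N\setminus\nu$ gives an isotopy from $\delta$ to the Dehn twist along $\partial\nu$ defined by the restricted action, or to its inverse. We may take the action on $\nu$ to be linear. It is then given by a homomorphism to the group $\SO(3)\times U(1)$ of unitary automorphisms of $\cO(-4)$ covering rotations of $S$.

Both $\partial\nu$ and $\partial B_2$ are the homogeneous space $\SO(3)/(\Z/2)$. Under this identification, $\SO(3)$ acts through the isometries of $\RP^2$, and $U(1)$ acts by the geodesic flow. The $\SO(3)$-action extends over $B_2$, so loops in this factor give twists isotopic to the identity. The generating loop of $U(1)$ gives $\tau$. Hence $\delta=\tau^j$ in $\pi_0(\Diff^+(X))$ for some integer $j$.

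Suppose that $\tau$ is smoothly isotopic to the identity of $X$. Then so is $\delta$, and we derive a contradiction. Let $f$ be the square root of $\delta$ constructed in the proof of Proposition~\ref{prop:milnor}. The involution of $M$ has a fixed surface. We blow up at points of this surface, so that the involution lifts to $M\#k\CPb$ and fixes each exceptional class. The resulting $f\in\Diff^+(X)$ satisfies $f^2=\delta$ and acts trivially on $H^2(X;\Z/2)$. Also $m(f)=b^+(M)=6$. By Lemma~\ref{lem:fano} and Theorem~\ref{thm:root}, $\delta$ is not isotopic to the identity.

Finally, $\tau$ is supported in a rational homology ball, so it acts trivially on $H^2(X;\Z)$. It is therefore topologically isotopic to the identity \cite{Qu,GGHKP}.
\end{proof}

\section{Comparison with the families Bauer--Furuta invariant}

We keep the notation of Subsection~\ref{subsec:projective}. The class $K$ vanishes on $M$ and has square $1$, so
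\[
H^2(Y;\Z)=H^2(M;\Z)\oplus\Z K .
\]
The first summand is even and unimodular, of signature $(6,38)$. Let $Y_\tau\to S^1$ be the mapping torus of $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:BF}(1)]
It suffices to find a fiberwise metric and a family of perturbing 2-forms on $Y_\tau$ for which the Seiberg--Witten equations have no solution. In that case the monopole map misses an $S^1$-fixed section of its target. The complement of this section contracts equivariantly and fiberwise to the section at infinity.

Suppose first that $c_1(\fs)\notin\Z K$. Let $G$ be the group generated by the Dehn twists in the vanishing spheres of $M$. Its action on $H^2(M;\C)$ is irreducible, because the form is nondegenerate and the Dynkin diagram is connected \cite{Eb}. Its image is infinite, because the form is indefinite. The vectors with finite orbit form an invariant subspace, which must therefore be zero. So $\fs$ has infinite $G$-orbit.

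Fix a fiberwise metric on $Y_\tau$. The usual curvature bound \cite{Wi} is uniform over the compact base. It shows that only finitely many spin$^c$ structures with a given value of $c_1^2$ admit solutions. Hence there are no solutions for $g^*\fs$, for some $g\in G$. The supports of $g$ and $\tau$ are disjoint, so $g$ induces an automorphism of $Y_\tau$. Transporting the metric by this automorphism gives a family with no solutions for $\fs$. This argument applies to both orientations.

Suppose next that $c_1(\fs)=mK$, where $m$ is odd and $|m|\geq3$. The manifold $Y$ is the symplectic sum of $E(4)$ and $\CP^2$ along $S$ and a conic \cite{Go}. In this structure $\omega$, the core of $B_2$ is Lagrangian, and $\tau$ can be taken to be a symplectomorphism \cite{Se}. Choose the sign of $K$ so that it is the canonical class. Then $K\cdot[\omega]>0$ by \cite{Ta}.

Give the fibers of $Y_\tau$ metrics compatible with $\omega$, and perturb the equations by a large multiple of $\omega$. Taubes's estimate \cite{Ta} holds uniformly over the circle. It shows that there are no solutions for $c_1=-K+2e$ when $e\cdot[\omega]<0$. This covers $m\leq-3$, and conjugation covers $m\geq3$.

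For the reversed orientation and $c_1(\fs)=mK$, the formal dimension is $-(m^2+187)/4<-1$. So a generic family of perturbations has no solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BF}(2)]
The Dirac index has complex rank $(K^2-\sigma(Y))/8=4$, and $b^+(Y)=7$. Choose a complex framing of the index. By \cite[Proposition 3.4]{BF}, the equivariant invariant of $Y_\tau$ lies in
\[
\pi^6_s(\CP^3)\oplus\pi^5_s(\CP^3).
\]
Its first component is the invariant $\beta$ of $(Y,\fs)$, which generates $\pi^6_s(\CP^3)\cong\Z$. Its second component is the difference between the invariants of $\tau$ and of the identity.

Since $Sq^2$ vanishes on $H^4(\CP^3;\Z/2)$, the second group is $\Z/2$, generated by $\eta\beta$. Forgetting the circle action sends $\beta$ to $\eta$ \cite[Proposition 4.4]{Ba}. It therefore maps this $\Z/2$ isomorphically onto $\pi_2^s$. Changing the framing by a generator of $\pi_1(U)$ changes the nonequivariant class by $\eta^2$; see \cite[Proposition 2.1]{Bar} or \cite[Lemma 3.2]{Ko26}. So the second component vanishes for a suitable framing.
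\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BF}(3)]
On $Y'=7\CP^2\#38\CPb$, consider the characteristic class
\[
K'=(3,3,3,3,1,1,1;\,1,\dots,1).
\]
It has square $1$, so its orthogonal complement is even and unimodular of signature $(6,38)$. By the classification of indefinite forms and Freedman's theorem, a homeomorphism from $Y'$ to $Y$ carries $K$ to $K'$.

Let $P\to\CP^1$ be the bundle of lines in $\cO\oplus\cO(1)\oplus\cO(1)$. The first summand gives a section with normal bundle $\cO(1)\oplus\cO(1)$, which is trivial as a real bundle. The complex structure gives a vertical spin$^c$ structure whose Dirac index is the trivial line bundle. Its first Chern class has degree $3$ on a line in a fiber and degree $2$ on the section. After tensoring with the pullback of $\cO(-1)$, it is trivial along the section and has index $\cO(-1)$.

Form the fiberwise connected sum of $P$, along this section, with the product family of $6\CP^2\#38\CPb$. This is a smooth $Y'$-bundle over $S^2$ with a vertical spin$^c$ structure restricting to $K'$. By excision its Dirac index is $\cO(-1)+\C^3$, which has $w_2\neq0$. Any other extension of $K'$ differs by a line bundle from the base, and changes the degree of the index by a multiple of $4$. The case of $-K'$ follows by conjugation.
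\end{proof}

\section{Questions}

Theorem~\ref{thm:constraint} does not apply to $E(n)$. For $n\geq3$, the invariant $D(E(n),w)$ can be odd only when $w\cdot F=1$, so there is no Fano subspace. In particular, we do not settle the question in \cite{Ko26} about the twist along the neck of $E(2k)\#E(2l)$.

\begin{ques}
Can instanton moduli spaces of positive dimension, or of higher rank, detect the boundary Dehn twist on a punctured $E(n)$ for further even values of $n$?
\end{ques}

Our obstruction takes values in $\Z/2$, so it says nothing about even powers.

\begin{ques}
What is the order of the projective twist in $\pi_0(\Diff^+(Y(4)))$?
\end{ques}

\end{document}
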